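\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\zz{\mathbb{Z}}
\def\rr{\mathbb{R}}
\def\cc{\mathbb{C}}
\def\qq{\mathbb{Q}}
\def\ff{\mathbb{F}}
\def\hh{\mathbb{H}}
\def\kh{\widetilde{Kh}}
\def\O{\mathcal{O}}
\def\C{\mathcal{C}}
\def\K{\mathcal{K}}
\def\L{\mathcal{L}}
\def\V{\mathcal{V}}
\def\T{\mathcal{T}}
\def\W{\mathcal{W}}
\def\s{\mathfrak{s}}
\def\e{\mathbf{e}}
\def\tor{\mathbf{t}}
\def\sS{\mathsf{S}}
\def\sT{\mathsf{T}}
\def\sig{\operatorname{sig}}
\def\sgn{\operatorname{sign}}

\begin{document}

\title{On the Khovanov homology of thin links and modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Manolescu and Ozsv\'ath showed that the Khovanov homology of a quasi-alternating link can be read off from its signature and Jones polynomial. We compute it from the branched double cover, and we do so for all thin links. The Heegaard Floer correction terms of the cover define a module of vector-valued modular forms. If the reduced Khovanov homology over $\zz/2\zz$ has rank equal to the determinant, then it is $\sigma$-thin, and its Betti numbers count the generators of this module by weight. In particular, thin knots with the same branched double cover have the same Khovanov homology. The proof compares the cube of resolutions with a line bundle on a power of the universal elliptic curve.
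\end{abstract}

\maketitle

\section{Introduction}

Let $L\subset S^3$ be an oriented link, with signature $\sigma=\sigma(L)$ and branched double cover $\Sigma(L)$. We write $\kh^{i,j}(L)$ for its reduced Khovanov homology over $\ff=\zz/2\zz$. Our conventions are those of \cite{MO}: the Jones polynomial is
$$V_L(t)=\sum_{i,j}(-1)^i\,t^j\dim\kh^{i,j}(L),$$
the right-handed trefoil has signature $-2$, and $\delta=j-i$. The link is \emph{thin} if $\kh(L)$ lies in one $\delta$-grading, and \emph{$\sigma$-thin} if that grading is $-\sigma/2$. A thin link satisfies $\dim\kh(L)=|V_L(-1)|=\det(L)$.

Lee \cite{Lee} proved that non-split alternating links are $\sigma$-thin. Manolescu and Ozsv\'ath \cite{MO} extended this to quasi-alternating links, over $\zz$, and proved the analogous statement for knot Floer homology over $\ff$. There are now versions for odd Khovanov homology \cite{ORS} and for knot Floer homology over $\zz$ \cite{Wong}. Thin links that are not quasi-alternating were found by Greene \cite{Gthin}, and Scaduto and Stoffregen \cite{SS} proved thinness over $\ff$ for the larger class of two-fold quasi-alternating links. All of these results reduce the homology to a polynomial, which remains as an input.

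Our purpose is to remove this input, and with it the quasi-alternating hypothesis. We will express $\kh(L)$ through the correction terms of $\Sigma(L)$.

Write $\e(x)=\exp(2\pi i x)$, and $q=\e(\tau)$ for $\tau$ in the upper half-plane $\hh$. Let $Y$ be an oriented rational homology sphere and $H=H^2(Y;\zz)$. Fix a self-conjugate Spin$^c$ structure $\s_0$, and for $h,h'\in H$ set
$$d_h=d(Y,\s_0+h),\qquad b(h,h')=\tfrac12\,(d_{h+h'}-d_h-d_{h'}+d_0)\in\qq/\zz.$$
For $k\in\zz$, let $M_k(Y)$ be the space of tuples $F=(F_h)_{h\in H}$ of holomorphic functions on $\hh$ such that $F_h\in q^{d_h/2}\,\cc[[q]]$ and
\begin{equation}\label{eq:def}
F_h(-1/\tau)=\tau^k\,\frac{\e(-d_0)}{\sqrt{|H|}}\sum_{h'\in H}\e\bigl(-b(h,h')\bigr)F_{h'}(\tau).
\end{equation}
The sum $M(Y)=\bigoplus_kM_k(Y)$ is a graded module over the ring $\cc[E_4,E_6]$ of modular forms.

\begin{theorem}\label{main}
Let $L$ be an oriented link with $\dim\kh(L)=\det(L)$. Then, for any choice of $\s_0$, the module $M(\Sigma(L))$ is free of rank $\det(L)$. If $\mu_k$ is the number of its generators of weight $k$, then
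$$\dim\kh^{i,j}(L)=\begin{cases}\mu_{2j-3i}&\text{if } j-i=-\sigma(L)/2,\\ 0&\text{otherwise.}\end{cases}$$
\end{theorem}

The hypothesis holds for all thin links. For quasi-alternating links the integral groups are free by \cite{MO}, so the theorem computes them as well.

For example, the double cover of the right-handed trefoil has $d_0=1/2$ and $d_{\pm1}=-1/6$. The generators have weights $2$, $0$ and $-1$; the last one is $\eta^{-2}\cdot(0,1,-1)$. They correspond to the bidegrees $(0,1)$, $(2,3)$ and $(3,4)$.

In the case of knots, the signature can also be recovered from the module.

\begin{corollary}\label{cover}
For a thin knot $L$ we have
$$\sigma(L)=-\frac23\sum_k(-1)^kk\,\mu_k,\qquad V_L(t)=t^{-3\sigma(L)/2}\sum_k(-1)^k\mu_k\,t^{-k}.$$
Hence the bigraded group $\kh(L)$ and the Jones polynomial depend only on the oriented manifold $\Sigma(L)$, and indeed only on the function $h\mapsto d_h$.
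\end{corollary}

The differential structure of modular forms also restricts which groups can occur.

\begin{corollary}\label{prime}
Let $L$ be a thin knot of prime determinant $p$. The even exponents occurring in $V_L$ form an arithmetic progression of difference two, and so do the odd ones. The span of $V_L$ is at most $p$. For each $p$, only finitely many bigraded groups arise as $\kh(L)$.
\end{corollary}

Neither corollary survives the removal of its hypotheses. Watson \cite{Wat} showed that Khovanov homology is not an invariant of $\Sigma(L)$ in general. The pretzel knots $P(3,-3,m)$ with $m$ large are thin and have determinant $9$, but their Jones polynomials have arbitrarily long gaps \cite{Sta}. Also, in Theorem~\ref{main} it is not enough to assume that $\Sigma(L)$ is an $L$-space: the torus knot $T(3,5)$ has determinant one and homology of rank seven.

Let us compare these statements with earlier work. Daemi \cite{Dae} used abelian gauge theory to build a $\delta$-graded spectral sequence from Khovanov homology to the plane Floer homology of $\Sigma(L)$. We regard the $\sigma$-thinness in Theorem~\ref{main} as implicit in his work, and the spectral sequence of Section~\ref{sec:cube} as an algebraic counterpart of his. The new content of the theorem is the formula for the Betti numbers. For alternating knots, the invariance in Corollary~\ref{cover} follows from Greene's theorem \cite{Gmut} that the correction terms determine the mutation class. The relation between $\sigma$ and the spin correction terms is known for quasi-alternating links \cite{LO} and for thin knots \cite{LRS}. The bound on the span in Corollary~\ref{prime} is known for quasi-alternating links \cite{QAC}. For alternating diagrams, our modules are modules of weak Jacobi forms; those of rank one and two were computed in \cite{EZ} and \cite{WW}.

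We do not improve the knot Floer theorem of \cite{MO}. By Nahm's spectral sequence \cite{Nahm}, the knots in Theorem~\ref{main} are Floer thin over $\ff$, but our method does not locate their diagonal. Nor does it apply to links that are only assumed thin over $\qq$.

The paper is organized as follows. In Section~\ref{sec:cube} we turn the Goeritz form into a line bundle on a family of abelian varieties over the compactified modular curve. Resolving this bundle by diagonals reproduces the cube of resolutions. For a thin link its direct image is then a sum of line bundles, with one summand for each generator of $\kh$. In Section~\ref{sec:modular} we identify the sections of this direct image with $M(\Sigma(L))$. The main point is to find the orders of vanishing at the cusp. We compute them for alternating diagrams and pass to the general case by polynomial interpolation, using the Turaev torsion.

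The use of diagonals for deletion and contraction goes back to \cite{EH}. Line bundles attached to linking matrices appear in \cite{GKMP}, and the view of vector-valued modular forms as sections of bundles on the modular curve is developed in \cite{CF}.

\section{The cube of resolutions and a line bundle}\label{sec:cube}

\subsection{The white graph}

Assume $\det(L)\ne0$. Choose a connected diagram of $L$ without nugatory crossings, having $n_+$ positive and $n_-$ negative crossings, and color it in checkerboard fashion. The white graph has the white regions $0,\dots,n$ as vertices and the set $\C$ of crossings as edges. Put
$$\Lambda=\zz^{n+1}/\zz(1,\dots,1).$$
Orient the edges arbitrarily. An edge $c$ from $u$ to $v$ defines a functional $\ell_c\in\Lambda^*$, namely $\ell_c(x)=x_v-x_u$.

Set $w_c=1$ if the $0$-resolution at $c$ joins the two white regions, and $w_c=-1$ if the $1$-resolution does. Let $\C_\pm=\{c:w_c=\pm1\}$. The form
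$$Q=Q_w=\sum_{c\in\C}w_c\,\ell_c^2$$
is the negative of the Goeritz form, so $|\det Q|=\det(L)$. Let $\nu$ be its number of negative eigenvalues. The correction term in the Gordon--Litherland formula \cite{GL} is the sum of $-w_c$ over the crossings whose oriented resolution keeps the white regions apart. This sum is $n_+-|\C_+|$, so
\begin{equation}\label{eq:gl}
\sigma=-\sig Q+|\C_+|-n_+.
\end{equation}

We label a complete resolution by the set $S\subset\C$ of crossings at which the white regions are joined. Its number of $1$-resolutions is
$$r(S)=|S\cap\C_-|+|\C_+\setminus S|.$$
Let $U_S$ and $Z_S$ be the cokernel and kernel of the map $\zz^S\to\Lambda^*$, $c\mapsto\ell_c$. Both are free, and $Z_S$ is the group of cycles in $S$. Define
$$\Gamma_S=\textstyle\bigwedge U_S\otimes\bigwedge Z_S,$$
with $U_S$ in degree $1$ and $Z_S$ in degree $-1$.

For $c\notin S$ there is a natural algebra map $\iota:\Gamma_S\to\Gamma_{S\cup c}$. There is also a $\Gamma_S$-linear map $g:\Gamma_{S\cup c}\to\Gamma_S$, defined as follows. If $c$ joins two components of the spanning subgraph $S$, then $g(1)=\ell_c$. If $c$ closes a cycle $\gamma$, in which it has coefficient one, then $g(1)=0$ and $g(\gamma)=1$.

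\begin{lemma}\label{cube}
Consider the cube with vertices $\Gamma_S$, whose edge maps are $\iota$ for $c\in\C_-$ and $g$ for $c\in\C_+$. Its reduction mod $2$ is the reduced Khovanov complex. An element of degree $p$ in $\Gamma_S$ has gradings
$$i=r(S)-n_-,\qquad \delta=\nu-m-\sigma/2,\qquad\text{where } m=p+|S\cap\C_-|.$$
\end{lemma}

\noindent\textbf{Proof.} Over $\ff$, the reduced group of a resolution is the exterior algebra on the space of sums of an even number of circles. A merge acts by the quotient map, and a split by multiplication with the sum of the two new circles \cite{ORS}.

The circles are the edges of a bipartite tree whose vertices are the regions of the resolution. Sending a circle to the sum of its two adjacent regions identifies the even sums of circles with the direct sum of the even sums of white regions and the even sums of black regions. The first summand is $U_S\otimes\ff$. By Alexander duality the second is $Z_S^*\otimes\ff$. We identify $\bigwedge Z_S^*$ with $\bigwedge Z_S$ by contracting with a volume element.

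If $c$ joins two components, then passing from $S$ to $S\cup c$ merges two circles whose sum is $\ell_c$. So the merge is $\iota$ and the reverse split is $g$. If $c$ closes a cycle, then passing from $S$ to $S\cup c$ splits a circle into two, whose sum is the functional on $Z_{S\cup c}$ given by the coefficient of $c$. After contraction with the volume elements, the split becomes $\iota$ and the reverse merge becomes $g$.

Let $u$ and $z$ be the ranks of $U_S$ and $Z_S$, so that $u-z=n-|S|$. Our element has exterior degree $p+z$ in the circles. Therefore
$$2j=(u+z)-2(p+z)+r(S)+n_+-2n_-.$$
Since $|S|+r(S)=2|S\cap\C_-|+|\C_+|$, we get $2\delta=n-|\C_+|+n_+-2m$. Now apply \eqref{eq:gl}. \hfill$\square$

\subsection{A family of abelian varieties}

Let $B$ be the orbifold $\hh/SL_2(\zz)$ with its cusp added, and let $\omega$ be the Hodge bundle. Thus $B$ is the weighted projective line $\mathbb P(4,6)$, and
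\begin{equation}\label{eq:B}
\bigoplus_kH^0(B,\omega^k)=\cc[E_4,E_6],\qquad H^1(B,\omega^k)=0\ \text{ for }k\ge0.
\end{equation}
The abelian varieties $\Lambda_\cc/(\Lambda+\tau\Lambda)=\Lambda\otimes E_\tau$, where $E_\tau=\cc/(\zz+\tau\zz)$, form a family over $\hh/SL_2(\zz)$. We denote the fiber coordinate by $z\in\Lambda_\cc$, and extend the family over the cusp by Mumford's construction \cite{Mum2}.

The hyperplanes $x_u-x_v\in\zz$ cut $\Lambda_\rr$ into a unimodular triangulation $\T$ with vertex set $\Lambda$. The cones over the simplices of $\T\times\{1\}$ define a smooth toric variety, whose open torus has coordinates $(\e(z),q)$. Let $\widetilde X$ be its part with $|q|<1$. The lattice $\Lambda$ acts freely and properly on $\widetilde X$ by $z\mapsto z+\tau x$, and the quotient extends our family. We obtain a proper flat map $\pi:X\to B$.

Each simplex $\alpha$ gives a smooth projective toric variety $R_\alpha\subset\widetilde X$. The locus $q=0$ is a reduced normal crossing divisor, with components $R_x$ for $x\in\Lambda$. Hence the fiber $X_\infty$ of $\pi$ over the cusp has a resolution
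\begin{equation}\label{eq:strata}
0\to\O_{X_\infty}\to\bigoplus_{\dim\alpha=0}\O_{R_\alpha}\to\bigoplus_{\dim\alpha=1}\O_{R_\alpha}\to\cdots,
\end{equation}
where $\alpha$ runs over $\T/\Lambda$ and the sheaves are pushed forward to $X$.

Let $\Delta_c\subset X$ be the closure of the locus $\ell_c(z)\in\zz+\tau\zz$. Let $\K_c=[\O(-\Delta_c)\to\O]$, in degrees $-1$ and $0$, and put $\K_S=\bigotimes_{c\in S}\K_c$.

\begin{lemma}\label{koszul}
The divisor $\Delta_c$ is smooth, with conormal bundle $\pi^*\omega$. The sheaf $R^p\pi_*\K_S$ is a direct sum of copies of $\omega^{-p}$, and its rank is that of the degree $p$ part of $\Gamma_S$.
\end{lemma}

\noindent\textbf{Proof.} We first show that $R^p\pi_*\O_X=\bigwedge^p\Lambda^*\otimes\omega^{-p}$. Away from the cusp this is standard. Near the cusp, the covering by $\widetilde X$ gives a map $H^p(\Lambda;\cc)\otimes\O\to R^p\pi_*\O_X$. It is an isomorphism on the fibers with $q\ne0$, where it corresponds to the usual trivialization of $\omega$ by $dz$. It is also an isomorphism on $X_\infty$. This follows from \eqref{eq:strata}, because $H^*(R_\alpha,\O)=\cc$ and $\Lambda_\rr$ is contractible.

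Next, each hyperplane $\ell_c=\text{integer}$ is a subcomplex of $\T$. So the preimage of $\Delta_c$ in $\widetilde X$ is a disjoint union of smooth toric subvarieties, each of the form $\e(\ell_c(z))=q^a$ with $a\in\zz$. Similarly, $\Delta_S=\bigcap_{c\in S}\Delta_c$ is the space $X$ associated with the graph in which $S$ has been contracted.

Near any point of $\Delta_S$, the divisors $\Delta_c$ with $c\in S$ are cut out by the functions $\ell_c(z)$ minus a period. These are linear functions of local coordinates, and the linear relations among them are given by $Z_S$. Their differentials identify the conormal bundles with $\pi^*\omega$. It follows that the cohomology sheaf of $\K_S$ in degree $-s$ is $\bigwedge^sZ_S\otimes\omega^s\otimes\O_{\Delta_S}$.

We therefore have a spectral sequence
\begin{equation}\label{eq:leray}
E_2^{a,-s}=\textstyle\bigwedge^aU_S\otimes\bigwedge^sZ_S\otimes\omega^{s-a}\ \Longrightarrow\ R^{a-s}\pi_*\K_S.
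\end{equation}
Any differential would lower the power of $\omega$ by one, so it vanishes by \eqref{eq:B}. The extensions split because $H^1(B,\O)=0$. \hfill$\square$

\medskip
There are two natural maps,
\begin{equation}\label{eq:edges}
\O\to\K_c\qquad\text{and}\qquad\K_c(\Delta_c)[-1]\to\O,
\end{equation}
the inclusion of one term and the projection onto one term. By Lemma~\ref{koszul}, $\K_c(\Delta_c)$ is quasi-isomorphic to $\K_c\otimes\omega^{-1}$.

\begin{lemma}\label{edges}
Let $A=\Lambda\otimes E$ be a smooth fiber of $\pi$. There are isomorphisms $\Gamma_S\otimes\cc\cong H^*(A,\K_S)$ under which the maps \eqref{eq:edges}, tensored with $\K_S$, induce $\iota$ and $g$, up to Koszul signs.
\end{lemma}

\noindent\textbf{Proof.} Let $f_S=(\ell_c)_{c\in S}:A\to E^S$, and write $\O_0$ for the skyscraper sheaf at the origin. On $A$ we have $\K_S=Lf_S^*\O_0$, and $H^*(A,\K_S)$ is a graded-commutative algebra. After choosing a nonzero tangent vector to $E$, the second map in \eqref{eq:edges} is the pullback by $\ell_c$ of a morphism $g_0:\O_0[-1]\to\O_E$. Let $\xi=g_0(1)\in H^1(E,\O)$. Let $t\in\operatorname{Tor}_1^{\O_E}(\cc,\cc)=T_0^*E$ be the element sent to $1$ by the derived restriction of $g_0$ to the origin.

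The assignment $\ell\mapsto\ell^*\xi$ is additive. It gives a map $U_S\to H^1(A,\K_S)$, because $\xi$ maps to zero in $H^1(E,\O_0)$.

For the cycles, consider the projection $\varpi:E^S\to P=\operatorname{Hom}(Z_S,E)$. We have $\varpi\circ f_S=0$. Pulling back the natural map $L\varpi^*\O_0\to\O_0$ along $f_S$ therefore gives a map
$$\O_A\otimes\bigl(\cc\otimes^L_{\O_P}\cc\bigr)\to\K_S.$$
Since $\operatorname{Tor}_1^{\O_P}(\cc,\cc)=Z_S\otimes\cc t$, we obtain a linear map $Z_S\to H^{-1}(A,\K_S)$.

These two maps define an algebra homomorphism $\Gamma_S\otimes\cc\to H^*(A,\K_S)$. It is an isomorphism, since on associated graded algebras it is the identification in \eqref{eq:leray}. The construction is compatible with enlarging $S$, so the first map in \eqref{eq:edges} induces $\iota$.

The second map is $\Gamma_S$-linear and sends $1$ to $\ell_c^*\xi$. If $c$ joins two components, then $\iota$ is onto, and the map must be $g$. If $c$ closes a cycle $\gamma$, consider the automorphism of $E^S\times E$ that replaces the last coordinate by the linear combination $\gamma$ of all the coordinates. It is the identity on $\{0\}\times E$, so it preserves $\mathrm{id}\boxtimes g_0$. It turns $f_{S\cup c}$ into $(f_S,0)$. Our map thus becomes the identity of $\K_S$ tensored with the restriction of $g_0$ to the origin, and it sends $\gamma$ to $1$. \hfill$\square$

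\subsection{A spectral sequence}

Consider the line bundle
$$\L=\L_w=\O_X\Bigl(\sum_cw_c\Delta_c\Bigr).$$
On a smooth fiber, its Hermitian form is $Q/\operatorname{Im}\tau$. By the index theorem and the Riemann--Roch theorem \cite[\S16]{Mum1}, its cohomology there lies in degree $\nu$ and has dimension $|\det Q|=\det(L)$.

\begin{proposition}\label{split}
For any link with $\det(L)\ne0$, the part of $\kh(L)$ in $\delta$-grading $-\sigma/2$ has dimension at least $\det(L)$. If $\dim\kh(L)=\det(L)$, then $L$ is $\sigma$-thin, $R^m\pi_*\L=0$ for $m\ne\nu$, and there is an integer $a_0$ such that
$$\V:=R^\nu\pi_*\L\ \cong\ \bigoplus_{i,j}\bigl(\omega^{i+a_0}\bigr)^{\oplus\dim\kh^{i,j}(L)}.$$
\end{proposition}

\noindent\textbf{Proof.} The bundle $\O(-\Delta_c)$ is quasi-isomorphic to the shifted cone of the first map in \eqref{eq:edges}, with subcomplex $\K_c[-1]$ and quotient $\O$. The bundle $\O(\Delta_c)$ is quasi-isomorphic to the cone of the second map, with subcomplex $\O$ and quotient $\K_c(\Delta_c)$. Taking the tensor product over all crossings, we get a complex quasi-isomorphic to $\L$. It is filtered by $r(S)$, with pieces
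$$\K_S\otimes\omega^{-|S\cap\C_+|}\,\bigl[-|S\cap\C_-|\bigr].$$
This gives a spectral sequence of sheaves on $B$ converging to $R\pi_*\L$.

By Lemma~\ref{koszul}, the part of $E_1$ in filtration degree $r$ and total degree $m$ is a sum of copies of $\omega^{r-m-|\C_+|}$. The differential $d_1$ preserves this exponent. It is therefore given by constant matrices, which can be computed on one fiber. By Lemmas~\ref{edges} and~\ref{cube}, these are integer matrices whose reductions mod $2$ form the reduced Khovanov differential.

Consequently the part of $E_2$ in degrees $(r,m)$ is again a sum of copies of $\omega^{r-m-|\C_+|}$. By the universal coefficient theorem, its rank is at most the dimension of $\kh(L)$ in the gradings $i=r-n_-$ and $\delta=\nu-m-\sigma/2$. The abutment has rank $\det(L)$ in degree $m=\nu$, which proves the first claim.

If $\dim\kh(L)=\det(L)$, all these inequalities are equalities, and $E_2$ lies in total degree $\nu$. Thus $E_2=E_\infty$. The resulting filtration of $\V$ has the higher powers of $\omega$ as subbundles, so it splits by \eqref{eq:B}. \hfill$\square$

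\section{Modular forms and correction terms}\label{sec:modular}

From now on we assume that $\dim\kh(L)=\det(L)$. Note that this forces $\det(L)\neq0$, because $V_L(1)\ne0$.

We write $Q(x,y)$ for the bilinear form with $Q(x,x)=Q(x)$. A covector $K\in\Lambda^*$ is \emph{characteristic} if $K(x)\equiv Q(x)\pmod 2$ for all $x\in\Lambda$. Its square for the dual form $Q^{-1}$ is denoted $K^2$. Put
$$\Lambda'=Q^{-1}\Lambda^*,\qquad H=\Lambda'/\Lambda,$$
and choose $\kappa\in\Lambda$ such that $Q\kappa$ is characteristic. The characteristic covectors are then those of the form $K=Q(\kappa+2h,\cdot)$ with $h\in\Lambda'$. In this way their classes modulo $2Q\Lambda$ are indexed by $H$, and we write $K\in h$.

\subsection{The heat connection}

For $\zeta=\e(u)$, let
$$\varphi(\tau,u)=(\zeta^{1/2}-\zeta^{-1/2})\prod_{m\ge1}\frac{(1-q^m\zeta)(1-q^m\zeta^{-1})}{(1-q^m)^2}.$$
This is the odd Jacobi form of weight $-1$ and index $1/2$. Multiplication by $\prod_c\varphi(\tau,\ell_c(z))^{w_c}$ turns local sections of $\L$ into holomorphic functions $G(\tau,z)$. For $y\in\Lambda'$, define
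\begin{align*}
(a_yG)(\tau,z)&=(-1)^{Q(\kappa,y)}\,G(\tau,z+y),\\
(b_yG)(\tau,z)&=(-1)^{Q(\kappa,y)}\,\e\bigl(\tau Q(y)/2+Q(y,z)\bigr)\,G(\tau,z+\tau y).
\end{align*}
The sections of $\L$ over $\hh$ are the functions fixed by $a_x$ and $b_x$ for all $x\in\Lambda$. So $a$ and $b$ define two actions of $H$ on $\V|_\hh$, and they satisfy
$$a_yb_h=\e(Q(y,h))\,b_ha_y.$$
Sections of $\L\otimes\omega^k$ transform under $SL_2(\zz)$ as Jacobi forms of weight $k-\sum w_c$.

The product formula shows that $\varphi(\tau,\ell_c(z))$ has order $-\ell_c(x)^2/2$ along $R_x$. Hence the pullback of $\L$ to $\widetilde X$ is a toric line bundle, equivariant for a double cover of the torus. Its sections on a toric chart are series in those monomials
\begin{equation}\label{eq:mono}
q^m\,\e(K(z)/2),\qquad m\in\zz,\ K\text{ characteristic},
\end{equation}
for which $m+K(x)/2\ge-Q(x)/2$ at each vertex $x$ of the corresponding simplex. If $K\in h$, then $a_y$ multiplies this monomial by $\e(Q(y,h))$.

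Consider the heat operator
$$\nabla=\frac1{2\pi i}\frac{\partial}{\partial\tau}-\frac12\,Q^{-1}\Bigl(\frac1{2\pi i}\frac{\partial}{\partial z}\Bigr).$$
It multiplies the monomial \eqref{eq:mono} by $m-K^2/8$, and it commutes with every $a_y$ and $b_y$. It therefore acts on the sheaf $\L$, both over $\hh$ and near the cusp. It satisfies the Leibniz rule for functions of $\tau$, so it induces a connection on $\V|_\hh$ with a logarithmic pole at the cusp.

The operators $b_h$ permute the eigenspaces of the action $a$ simply transitively. Since $\V$ has rank $|H|$, these eigenspaces are line bundles $\V_h$. They extend over the cusp, as the $a_y$ do. Let $\epsilon_h$ be the residue of $\nabla$ on $\V_h$.

\begin{lemma}\label{sections}
There are constants $\rho\in\cc^*$ and $k_1\in\rr$ with the following property. For every $k\in\zz$, the space $H^0(B,\V\otimes\omega^k)$ is identified with the space of tuples of holomorphic functions $F_h\in q^{\epsilon_h}\cc[[q]]$ on $\hh$ such that
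$$F_h(-1/\tau)=\rho\,\tau^{k+k_1}\sum_{h'}\e(Q(h,h'))\,F_{h'}(\tau).$$
These identifications are $\cc[E_4,E_6]$-linear.
\end{lemma}

\noindent\textbf{Proof.} Let $v_0$ be a nonzero flat section of $\V_0$ over $\hh$, and set $v_h=b_hv_0$. We write a section of $\V|_\hh$ as $\sum F_hv_h$. A local generator of $\V_h$ at the cusp is $q^{\epsilon_h}v_h$ times a unit. So the section is invariant under $\tau\mapsto\tau+1$ and holomorphic at the cusp exactly when $F_h\in q^{\epsilon_h}\cc[[q]]$ for all $h$.

Now define
$$(\mathcal SG)(\tau,z)=\tau^{-n/2}\,\e\bigl(-Q(z)/2\tau\bigr)\,G(-1/\tau,z/\tau).$$
Direct calculation gives
$$\nabla\mathcal S=\tau^{-2}\mathcal S\nabla,\qquad a_y\mathcal S=\mathcal Sb_{-y},\qquad b_y\mathcal S=\mathcal Sa_y.$$
(The first identity is the usual covariance of the heat operator. It does not require $Q$ to be definite.) Thus $\mathcal Sv_0$ is flat and fixed by every $b_y$, so it is a constant multiple of $\sum v_{h'}$. It follows that $\mathcal Sv_h=a_{-h}\mathcal Sv_0$ is the same multiple of $\sum_{h'}\e(-Q(h,h'))v_{h'}$. The action of $\tau\mapsto-1/\tau$ in weight $k-\sum w_c$ is $\tau^{n/2-k+\sum w_c}\mathcal S$. Invariance under this action is the stated equation. \hfill$\square$

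\subsection{The residues}

In this subsection and the next we keep the white graph fixed and let the weights $w$ range over $\zz^\C$. We write $w^0$ for the weights of $L$. Replacing each edge $c$ by $|w_c|$ parallel edges of sign $\sgn(w_c)$ gives a diagram of a link $L_w$, with form $Q_w$ and line bundle $\L_w$.

We call $w$ \emph{positive} if all $w_c>0$. In that case the diagram is connected and alternating, so $L_w$ is thin by \cite{MO}, and everything above applies to it.

Choose a representative $\alpha$ containing the vertex $0$ for each class in $\T/\Lambda$. The cohomology of $\L_w$ on $R_\alpha$ is a finite sum of weight spaces, with characters $\e(K(z)/2)$. Define integers $P_w(K)$ by the equivariant Euler characteristic
$$\sum_KP_w(K)\,\e(K(z)/2)=\sum_\alpha(-1)^{\dim\alpha}\,\chi(R_\alpha,\L_w).$$

\begin{lemma}\label{residue}
Suppose $w=w^0$ or $w$ is positive. Then
$$\epsilon_h=-\sgn(\det Q_w)\sum_{K\in h}P_w(K)\,K^2/8.$$
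If $w$ is positive, we also have $\epsilon_h=-\min_{K\in h}K^2/8$.
\end{lemma}

\noindent\textbf{Proof.} By Proposition~\ref{split} and base change, $H^*(X_\infty,\L_w)$ is the fiber of $\V$ at the cusp, placed in degree $\nu$. The residue is induced by the action of $\nabla$ on $\L_w|_{X_\infty}$. Both $\nabla$ and the $a_y$ act on the resolution \eqref{eq:strata} tensored with $\L_w$, because they preserve the ideals of the toric strata.

On a stratum $R_\alpha\subset R_0$ only the monomials with $m=0$ survive. So $\nabla$ acts on the weight space of $K$ by $-K^2/8$. Taking the alternating sum of the traces of $\nabla$ on the $h$-eigenspaces gives the first formula, since $(-1)^\nu=\sgn(\det Q_w)$.

If $w$ is positive, then $\nu=0$. The line $\V_h$ is spanned over $\hh$ by the flat theta series
$$\theta_h=\sum_{K\in h}\pm\, q^{K^2/8}\,\e(K(z)/2).$$
By $\Lambda$-invariance, a multiple of $\theta_h$ extends over the cusp exactly when it extends along $R_0$, that is, when it involves only non-negative integer powers of $q$. So $q^{-\min K^2/8}\theta_h$ is a local generator. \hfill$\square$

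\medskip
Fix $y\in\Lambda'\setminus\Lambda$, where $\Lambda'$ refers to $w^0$, and an integer $N>0$ with $Ny\in\Lambda$. Let $\W$ be the set of $w\in w^0+2N\zz^\C$ with $\det Q_w\ne0$. For all $w\in\W$ we have $Q_wy\in\Lambda^*$, and the characteristic covectors are the same. Set
$$\Phi(w)=\sum_KP_w(K)\,\frac{K^2}{8}\,\e(K(y)/2),$$
where $K^2$ is computed using $Q_w$.

\begin{lemma}\label{polyone}
The function $\det(Q_w)\,\Phi(w)$ on $\W$ is a polynomial in $w$.
\end{lemma}

\noindent\textbf{Proof.} The fixed points of the torus on $R_\alpha$ correspond to the top-dimensional simplices $\beta\supset\alpha$. The fiber of $\L_w$ at such a point has character $\e(K_{\beta,w}(z)/2)$, where $K_{\beta,w}\in\Lambda^*$ is linear in $w$. The holomorphic Lefschetz formula gives
$$\sum_KP_w(K)\,\e(K(z)/2)=\sum_\beta\psi_\beta(z)\,\e(K_{\beta,w}(z)/2),$$
a finite sum in which the meromorphic functions $\psi_\beta$ do not depend on $w$.

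To obtain $\det(Q_w)\Phi(w)$, we apply to this function a second order operator with constant coefficients, and evaluate at $y$. The coefficients are multiples of the entries of the adjugate of $Q_w$, so they are polynomials in $w$. The value at $y$ can be computed as the constant term of the Laurent expansion along a fixed generic line through $y$. Each $\beta$ then contributes a polynomial in $w$ times $\e(K_{\beta,w}(y)/2)$. The last factor is constant on $\W$. \hfill$\square$

\subsection{Comparison with the Turaev torsion}

We need a surgery description of $Y_w=-\Sigma(L_w)$ in which only the framings depend on $w$. Draw disjoint circles $C_v$ in the plane around the vertices, so that $C_u$ and $C_v$ come close to each other along each edge from $u$ to $v$. For each edge $c$, add a small unknot $C_c$ around these two strands, and a meridian $C'_c$ of $C_c$. Delete $C_0$. Give $C_v$ and $C_c$ framing $0$, and $C'_c$ framing $w_c$.

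Eliminating $C_c$ and $C_c'$ inserts $w_c$ full twists between the two strands. The result is the standard surgery diagram for the branched double cover (see \cite[Section 3]{Gtree}), here with linking matrix $Q_w$ and boundary $Y_w$.

The linking matrix $\widetilde Q_w$ of the full link is
$$\widetilde Q_w(x,s,s')=\sum_c\bigl(2s_c\,\ell_c(x)+2s_cs'_c+w_c{s'_c}^2\bigr),$$
and $\det\widetilde Q_w=(-1)^{|\C|}\det Q_w$. Handle slides split off an $S^2$-bundle summand for each pair $C_c,C'_c$. What remains is a $2$-handlebody with intersection form $Q_w$, whose lattice is embedded by
$$x\mapsto\tilde x=\bigl(x,\ (w_c\ell_c(x))_c,\ (-\ell_c(x))_c\bigr).$$
Through this handlebody, each characteristic covector $K$ determines a Spin$^c$ structure $\s_K$ on $Y_w$. We obtain a bijection between the classes modulo $2Q_w\Lambda$ and the Spin$^c$ structures. The self-conjugate ones are exactly those of the form $\s_{Q\kappa}$.

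We will use the following known results. Here $\tor(Y,\s)$ is the Turaev torsion function, which sums to zero over $\s$, and $\lambda$ is the Casson--Walker invariant in Casson's normalization.

\begin{enumerate}
\item[(a)] We have $d(Y_w,\s_K)\equiv(K^2-\sig Q_w)/4\pmod 2$. If $Q_w$ is positive definite, then $d(Y_w,\s_K)\le(K^2-n)/4$ \cite{OSabs}.
\item[(b)] If $w$ is positive, the correction terms of $Y_w$ are, as a multiset, the minima of $(K^2-n)/4$ over the classes of characteristic covectors \cite[Theorem 3.4]{OScov}. Together with (a), this gives $d(Y_w,\s_K)=\min(K'^2-n)/4$, the minimum being over the class of $K$.
\item[(c)] If $\dim\kh(L)=\det(L)$, then $\Sigma(L)$ is an $L$-space \cite{OScov}. For any $L$-space $Y$, we have $d(Y,\s)/2=\tor(Y,\s)-\lambda(Y)$ \cite{Rus}.
\item[(d)] If $\det(L)\ne0$, then $\lambda(\Sigma(L))=\sigma(L)/8-V_L'(-1)/\bigl(12V_L(-1)\bigr)$ \cite{Mul}.
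\item[(e)] Fix an oriented link in $S^3$ with $l$ components, a vector $K^0\in(2\zz)^l$, and a nontrivial homomorphism $\chi:\zz^l\to\cc^*$. Consider the framings $f\in\zz^l$ whose linking matrix $\widetilde Q_f$ is nonsingular and has image in $\ker\chi$. Let $Y_f$ be the surgered manifold, and $\s_f$ the Spin$^c$ structure with Chern vector $K^0+f$. Then
$$\sgn(\det\widetilde Q_f)\sum_{h\in\operatorname{coker}\widetilde Q_f}\tor(Y_f,\s_f+h)\,\chi(h)$$
is a polynomial in $f$.
\end{enumerate}

Statement (e) is a consequence of Turaev's surgery formula \cite[Section 9 and Appendix 2]{Tur}. Indeed, by \cite[Section 3]{DM}, the structures $\s_f$ all come from one charge, that is, from one Euler structure on the link exterior. In the formula, a filling whose core has $\chi\ne1$ contributes a factor independent of its framing. The other framings enter through determinants whose entries are affine in $f$. The sign converts the homology orientation induced by the link into the canonical one.

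\begin{proposition}\label{exponents}
For $w=w^0$, the number $\epsilon_h+d(Y_w,\s_K)/2$, where $K\in h$, is independent of $h$.
\end{proposition}

\noindent\textbf{Proof.} Fix $y$, $N$ and $\W$ as above. For $w\in\W$, set
$$\Psi(w)=\sgn(\det Q_w)\sum_{K\bmod 2Q_w\Lambda}\tor(Y_w,\s_K)\,\e(K(y)/2).$$
We claim that $\Psi$ is a polynomial in $w$.

If $\widetilde K$ is a Chern vector of the full link that restricts to $K$, then $K(y)=\widetilde K(\tilde y)$. As $w$ varies in $\W$, the vector $\tilde y$ changes by even integer vectors. Hence the character $\chi(h)=\e(h\cdot\tilde y)$ does not depend on $w$. It is nontrivial because $y\notin\Lambda$, and it kills the image of $\widetilde Q_w$ because $Q_wy\in\Lambda^*$.

Take $\widetilde K$ to be the vector of framings, so that $K^0=0$ in (e). Then $\widetilde K(\tilde y)=-\sum_c w_c\ell_c(y)$, which is constant modulo $2$ on $\W$. So $\Psi$ is a constant multiple of the expression in (e), and the claim follows.

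Now suppose that $w\in\W$ is positive or equal to $w^0$. A nontrivial character sums to zero, so Lemma~\ref{residue} and (c) give
\begin{equation}\label{eq:diff}
\Psi(w)-\Phi(w)=\sgn(\det Q_w)\sum_h\Bigl(\epsilon_h+\tfrac12\,d(Y_w,\s_{K_h})\Bigr)\,\e(K_h(y)/2),
\end{equation}
where $K_h$ is any covector in the class $h$.

If $w$ is positive, the term in parentheses equals $-n/8$ for every $h$, by Lemma~\ref{residue} and (b). So \eqref{eq:diff} vanishes. By Lemma~\ref{polyone} and the claim, $\det(Q_w)\bigl(\Psi(w)-\Phi(w)\bigr)$ is a polynomial on $\W$. It vanishes at all the positive points, which are Zariski dense. Hence it vanishes at $w^0$.

Up to a sign independent of $h$, we have $\e(K_h(y)/2)=\e(Q(y,h))$. As $y$ runs over $\Lambda'\setminus\Lambda$, these are all the nontrivial characters of $H$. The proposition follows by Fourier inversion. \hfill$\square$

\subsection{The weights of the generators}

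Let $w=w^0$, and choose $\kappa$ so that $\s_{Q\kappa}$ is the given structure $\s_0$. Since $\Sigma(L)=-Y_w$, the numbers $d_h$ from the introduction are $d_h=-d(Y_w,\s_K)$ for $K\in h$. By (a),
$$b(h,h')=-Q(h,h')\bmod\zz,\qquad 4d_0\in\zz.$$
Van der Blij's formula \cite{vdB} states that $\sum_h\e(K_h^2/8)=\sqrt{|H|}\,\e(\sig Q/8)$. Together with (a), it gives $\sum_h\e(d_h/2)=\sqrt{|H|}$.

Let $\sT$ be the diagonal matrix with entries $\e(d_h/2)$. Let $\sS$ be the matrix in \eqref{eq:def}, so that this equation reads $F(-1/\tau)=\tau^k\sS F(\tau)$. The square $\sS^2$ is $\e(-2d_0)$ times the permutation $h\mapsto-h$. Completing the square in the Gauss sum above shows that $\sT\sS\sT\sS\sT=\sS$. Thus
\begin{equation}\label{eq:braid}
(\sS\sT)^3=\sS^2,\qquad\sS^4=1.
\end{equation}

\medskip
\noindent\textbf{Proof of Theorem~\ref{main}.} Proposition~\ref{split} shows that $L$ is $\sigma$-thin. By Proposition~\ref{exponents}, $\epsilon_h=d_h/2+\epsilon$ for a constant $\epsilon\in\qq$. Multiply the tuples in Lemma~\ref{sections} by $\eta^{-24\epsilon}$, where $\eta$ is the Dedekind function. This identifies $H^0(B,\V\otimes\omega^k)$ with the space of tuples satisfying
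$$F_h\in q^{d_h/2}\cc[[q]],\qquad F(-1/\tau)=\rho'\,\tau^{k+k_0}\,\sS F(\tau).$$
Here $\rho'\in\cc^*$ and $k_0\in\rr$ do not depend on $k$, and we use the principal branch of the power.

For large $k$ there is a nonzero such $F$. On functions, the operators $F\mapsto\tau^{-k-k_0}F(-1/\tau)$ and $F\mapsto F(\tau+1)$ satisfy the first relation in \eqref{eq:braid}, and the fourth power of the first operator is $\e(-k_0)$. Applying these relations to $F$ and comparing with \eqref{eq:braid}, we find first that $\rho'=1$ and then that $k_0\in\zz$. Therefore
$$M_{k+k_0}(\Sigma(L))\cong H^0(B,\V\otimes\omega^k)\quad\text{for all }k\in\zz.$$

By Proposition~\ref{split}, $M(\Sigma(L))$ is free, with one generator of weight $-i+k_0-a_0$ for each basis element of $\kh^{i,j}(L)$. On the diagonal $\delta=-\sigma/2$ we have
$$2j-3i=-i-\sigma=-j-3\sigma/2.$$
So the weights agree with $2j-3i$ up to a common shift. To see that the shift is zero, we compare averages.

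The generators trivialize $\V$ over $\hh$ and at the cusp. So the determinant of the matrix that they form has no zeros on $\hh$, and has order $\sum_hd_h/2$ at the cusp. A suitable power of this determinant is a scalar modular form, possibly with a pole at the cusp. By the valence formula, the sum of the weights is $6\sum_hd_h$. By (c) and (d), the average weight is therefore
$$-12\lambda(\Sigma(L))=-\frac{3\sigma}2+\frac{V_L'(-1)}{V_L(-1)}.$$
Since $L$ is thin, all the terms of $V_L(-1)$ have the same argument. Hence $-V_L'(-1)/V_L(-1)$ is the average of $j$ over a basis of $\kh(L)$. The average weight is thus the average of $-j-3\sigma/2$, and the shift is zero. \hfill$\square$

\medskip
\noindent\textbf{Proof of Corollary~\ref{cover}.} For a knot, $j$ is an integer, so $k=2j-3i$ has the parity of $i$. Since $j=-k-3\sigma/2$, Theorem~\ref{main} gives the formula for $V_L$. The formula for $\sigma$ then follows from $V_L(1)=1$ and $V_L'(1)=0$. \hfill$\square$

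\medskip
\noindent\textbf{Proof of Corollary~\ref{prime}.} The first part is the no-gap argument of Franc and Mason \cite{FM}. Here $H=\zz/p\zz$ with $p$ odd. A form of weight $k$ takes values in the $(-1)^k$-eigenspace of $\sS^2$. The two eigenspaces are the spaces of even and of odd functions on $H$, of dimensions $(p\pm1)/2$. On each of them $\sT$ has distinct eigenvalues, and in an eigenbasis of $\sT$ the matrix $\sS$ has no zero entries. So each is irreducible under $\sS$ and $\sT$.

Suppose that, among the generators whose weights have the parity of $k$, some have weight at most $k$, some have weight at least $k+4$, and none has weight $k+2$. Let $M'$ be the submodule spanned by those of weight at most $k$. The Serre derivative $q\,\frac{d}{dq}-\frac{k'}{12}E_2$ maps $M_{k'}$ to $M_{k'+2}$. It therefore takes the generators of $M'$ into $M'$.

The values of all the generators are linearly independent at each $\tau$. So the values of the generators of $M'$ span a subbundle of the trivial bundle $\hh\times\cc^H$, and this subbundle is preserved by $d/d\tau$. It is therefore constant. It is then a proper nonzero subspace of one of the two eigenspaces, invariant under $\sS$ and $\sT$. This contradiction proves the statement about exponents.

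Next, consider the spectral sequence from $\kh(L)$ to the reduced filtered Bar-Natan homology \cite{Turner}, which is $\ff$ in degree $i=0$. Its $r$-th differential has bidegree $(1,r)$, so for a thin knot only the first one can be nonzero. Thus a basis of $\kh(L)$ consists of one element with $i=0$ and $(p-1)/2$ pairs of elements with consecutive values of $i$.

By the first part, the even values of $i$ fill out an interval of length at most $p-1$, and the odd values one of length at most $p-3$. Every odd value is adjacent to an even one. If the odd interval extends past the even one at both ends, the span is at most $p-3$. Otherwise it is at most $p$.

Finally, $i=0$ occurs, so $|i|\le p$ throughout. The identities $V_L(1)=1$ and $V_L'(1)=0$ give $\sigma/2=\sum(-1)^i\,i\dim\kh^{i,j}(L)$, which is bounded in terms of $p$. A group of dimension $p$ with bounded gradings has only finitely many possible forms. \hfill$\square$

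\begin{thebibliography}{GKMP}

\bibitem[vdB]{vdB} F. van der Blij, \emph{An invariant of quadratic forms mod $8$}, Indag. Math. 21 (1959).

\bibitem[CF]{CF} L. Candelori and C. Franc, \emph{Vector-valued modular forms and the modular orbifold of elliptic curves}, Int. J. Number Theory 13 (2017).

\bibitem[Da]{Dae} A. Daemi, \emph{Abelian gauge theory, knots and odd Khovanov homology}, arXiv:1508.07650.

\bibitem[DM]{DM} F. Deloup and G. Massuyeau, \emph{Reidemeister--Turaev torsion modulo one of rational homology three-spheres}, Geom. Topol. 7 (2003), 773--787.

\bibitem[EH]{EH} M. Eastwood and S. Huggett, \emph{Euler characteristics and chromatic polynomials}, European J. Combin. 28 (2007).

\bibitem[EZ]{EZ} M. Eichler and D. Zagier, \emph{The theory of Jacobi forms}, Birkh\"auser, 1985.

\bibitem[FM]{FM} C. Franc and G. Mason, \emph{On the structure of modules of vector-valued modular forms}, Ramanujan J. 47 (2018).

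\bibitem[GL]{GL} C. McA. Gordon and R. A. Litherland, \emph{On the signature of a link}, Invent. Math. 47 (1978).

\bibitem[G1]{Gthin} J. Greene, \emph{Homologically thin, non-quasi-alternating links}, arXiv:0906.2222.

\bibitem[G2]{Gmut} J. Greene, \emph{Lattices, graphs, and Conway mutation}, Invent. Math. 192 (2013).

\bibitem[G3]{Gtree} J. Greene, \emph{A spanning tree model for the Heegaard Floer homology of a branched double-cover}, J. Topol. 6 (2013).

\bibitem[GKMP]{GKMP} S. Gukov, V. Krushkal, L. Meier and D. Pei, \emph{A new approach to $(3+1)$-dimensional TQFTs via topological modular forms}, preprint, 2025.

\bibitem[Le]{Lee} E. S. Lee, \emph{An endomorphism of the Khovanov invariant}, Adv. Math. 197 (2005).

\bibitem[LRS]{LRS} J. Lin, D. Ruberman and N. Saveliev, \emph{On the Fr{\o}yshov invariant and monopole Lefschetz number}, arXiv:1802.07704.

\bibitem[LO]{LO} P. Lisca and B. Owens, \emph{Signatures, Heegaard Floer correction terms and quasi-alternating links}, Proc. Amer. Math. Soc. 143 (2015).

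\bibitem[MO]{MO} C. Manolescu and P. Ozsv\'ath, \emph{On the Khovanov and knot Floer homologies of quasi-alternating links}, arXiv:0708.3249.

\bibitem[Mul]{Mul} D. Mullins, \emph{The generalized Casson invariant for $2$-fold branched covers of $S^3$ and the Jones polynomial}, Topology 32 (1993).

\bibitem[Mu1]{Mum1} D. Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[Mu2]{Mum2} D. Mumford, \emph{An analytic construction of degenerating abelian varieties over complete rings}, Compositio Math. 24 (1972).

\bibitem[Na]{Nahm} G. Nahm, \emph{Spectral sequences in unoriented link Floer homology}, arXiv:2505.01914.

\bibitem[ORS]{ORS} P. Ozsv\'ath, J. Rasmussen and Z. Szab\'o, \emph{Odd Khovanov homology}, arXiv:0710.4300.

\bibitem[OS1]{OSabs} P. Ozsv\'ath and Z. Szab\'o, \emph{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. 173 (2003).

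\bibitem[OS2]{OScov} P. Ozsv\'ath and Z. Szab\'o, \emph{On the Heegaard Floer homology of branched double-covers}, Adv. Math. 194 (2005).

\bibitem[QAC]{QAC} K. Qazaqzeh, A. Al-Rhayyel and N. Chbili, \emph{On the Jones polynomial of quasi-alternating links, II}, arXiv:2308.01064.

\bibitem[Ru]{Rus} R. Rustamov, \emph{Surgery formula for the renormalized Euler characteristic of Heegaard Floer homology}, arXiv:math/0409294.

\bibitem[SS]{SS} C. Scaduto and M. Stoffregen, \emph{Two-fold quasi-alternating links, Khovanov homology and instanton homology}, Quantum Topol. 9 (2018).

\bibitem[St]{Sta} L. Starkston, \emph{The Khovanov homology of $(p,-p,q)$ pretzel knots}, J. Knot Theory Ramifications 21 (2012).

\bibitem[Tv]{Tur} V. Turaev, \emph{Surgery formula for torsions and Seiberg--Witten invariants of $3$-manifolds}, arXiv:math/0101108; see also \emph{Torsions of $3$-dimensional manifolds}, Birkh\"auser, 2002, Chapter VIII.

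\bibitem[Tn]{Turner} P. Turner, \emph{Calculating Bar-Natan's characteristic two Khovanov homology}, J. Knot Theory Ramifications 15 (2006).

\bibitem[WW]{WW} H. Wang and B. Williams, \emph{On weak Jacobi forms of rank two}, arXiv:2102.11190.

\bibitem[Wa]{Wat} L. Watson, \emph{A remark on Khovanov homology and two-fold branched covers}, Pacific J. Math. 245 (2010).

\bibitem[Wo]{Wong} C.-M. M. Wong, \emph{Grid diagrams and Manolescu's unoriented skein exact triangle for knot Floer homology}, arXiv:1305.2562.

\end{thebibliography}

\end{document}
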